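\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{examples}{Examples}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\supp}{\operatorname{supp}}

\title{Approximate identities in ideals of the Fourier algebra:\\ a converse to the Wiener--Ditkin theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $E$ be a closed subset of $\R^d$ or $\T^d$ that contains no line segment. We show that $E$ is a Ditkin set if and only if it is countable. If $E$ is uncountable, then no closed ideal of the Fourier algebra with hull $E$ has approximate units, bounded or not. Thus the nowhere dense Ditkin sets in $\R$ and $\T$ are exactly the countable closed sets, and neither the Cantor set nor the circle in the plane is a Ditkin set. We then determine the Ditkin submanifolds of $\R^d$ and the pseudo-amenable ideals whose hull contains no segment.
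\end{abstract}

\section*{Introduction}

In \cite{FR}, B.\ E.\ Forrest and V.\ Runde proved that the Fourier algebra $A(G)$ is amenable only if $G$ has an abelian subgroup of finite index. Their argument turns an approximate identity into algebraic structure. For amenable $G$, the hull of a closed ideal with a bounded approximate identity belongs to the coset ring (\cite{FKLS}), and they apply this to the anti-diagonal of $G\times G$.

What an \emph{unbounded} approximate identity says about the hull is a much older question, even for $G=\R$. A closed set $E$ is a Ditkin set, or C-set, if every $u\in A(G)$ that vanishes on $E$ is a limit of products $uv$, where $v$ has compact support disjoint from $E$. The notion goes back to V.\ Ditkin (\cite{Dit}) and A.\ P.\ Calder\'on (\cite{Cal}). By the Wiener--Ditkin theorem, countable closed sets are Ditkin sets. So are closed cosets and polyhedra (see \cite[Section 7.5]{Rud}).

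Every Ditkin set is a set of spectral synthesis, and the question of whether the converse holds is known as the C-set--S-set problem (see \cite[Section 7.5]{Rud} and \cite[Section 7]{ST}; compare \cite{Atz} for a counterexample in another regular algebra). The classical test cases are the Cantor set and the circle in $\R^2$, for which C.\ S.\ Herz established synthesis in \cite{Her1} and \cite{Her2}.

The closest earlier result known to us is due to H.\ P.\ Rosenthal (\cite{Ros}). He showed that a nowhere dense set lies in the coset ring if it is a \emph{strong} Ditkin set, i.e.\ if one sequence of functions $v$ serves all $u$. Such a sequence is bounded in the multiplier norm. The Ditkin condition itself provides no bound of this kind.

We prove that the Wiener--Ditkin theorem has a converse: \emph{a closed subset of $\R^d$ or $\T^d$ without line segments is a Ditkin set only if it is countable.} For every uncountable such set $E$, we construct a function $u$ vanishing on $E$ and a pseudomeasure $T$ such that $uT$ is a probability measure on $E$. Hence, in contrast to synthesis, the Ditkin property of these sets does not depend on their arithmetic. Both of Herz's sets fail it, as do all perfect Kronecker sets in $\T$.

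The proof has two independent parts. In Section 2, we find large finite subsets of $E$ whose short affine combinations avoid $E$. The use of inverse theorems there is modelled on work on sum-avoiding sets (\cite{SSV}, \cite{TV2}). In Section 3, we construct functions on free abelian groups whose level sets carry measures that depend almost linearly on the level. This is a finite version of the idea behind the counterexamples to synthesis of L.\ Schwartz (\cite{Sch}) and P.\ Malliavin (\cite{Mal}); averaging over a finite group of characters of an independent set is borrowed from S.\ W.\ Drury (\cite{Dru}). Section 4 combines the two parts in an iteration.

\section{Preliminaries}

Let $G$ be $\R^d$ or $\T^d$. A \emph{segment} is a non-degenerate line segment in $\R^d$, or the image of one in $\T^d$. The dual space of $A(G)$ is the space $PM(G)$ of pseudomeasures, on which $A(G)$ acts by $\langle v,uT\rangle=\langle uv,T\rangle$.

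For closed $E\subset G$, let $I(E)$ be the ideal of functions in $A(G)$ that vanish on $E$. Let $j(E)$ be the ideal of those with compact support disjoint from $E$, and let $J(E)$ be its closure. Every closed ideal with hull $E$ lies between $J(E)$ and $I(E)$, and $E$ is a \emph{set of synthesis} if these two coincide.

\begin{definition}
A closed set $E$ is a \emph{Ditkin set} if $u\in\overline{u\,j(E)}$ for every $u\in I(E)$. A closed ideal $I$ has \emph{approximate units} if $u\in\overline{uI}$ for every $u\in I$.
\end{definition}

Let $X$ be a finite set. For $a\in\Z^X$, put $|a|=\sum_x|a_x|$. For a finitely supported function $\nu$ on $\Z^X$, put
\[
 \hat\nu(z)=\sum_a\nu(a)z^a\quad(z\in\T^X),\qquad
 \|\nu\|_{PM}=\|\hat\nu\|_\infty,\qquad \|\nu\|_A=\|\hat\nu\|_1 .
\]
We use the following standard facts (\cite{Rud}). The algebra $A(\Z^X)$ is isometrically an ideal of $B(\Z^X)$. Indicator functions of cosets have norm one in $B(\Z^X)$, and composition with a group homomorphism does not increase the Fourier--Stieltjes norm. For every finite $K\subset\Z^X$, there is a finitely supported function that equals $1$ on $K$ and has $A$-norm at most $2$.

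If $X\subset\R^d$ is \emph{independent}, i.e.\ linearly independent over $\mathbb Q$, we identify $\Z^X$ with the subgroup of $\R^d$ generated by $X$. Then $\nu$ is a measure on $\R^d$, and by Kronecker's theorem its norm in $PM(\R^d)$ is $\|\nu\|_{PM}$.

\begin{lemma}\label{bump}
There is a constant $C$, depending only on $d$, with the following property. Let $E\subset\R^d$ be closed, let $X\subset\R^d$ be finite and independent, and let $K\subset\Z^X$ be finite. Let $g$ be a function on $\Z^X$ whose support is finite and disjoint from $E$. Then there is $f\in j(E)$ with $\|f\|_A\le C\|g\|_A$ that has the constant value $g(a)$ near each $a\in K$.
\end{lemma}

\begin{proof}
Fix a smooth, compactly supported $b(x)=\int\beta(\xi)e^{-i\xi\cdot x}\,d\xi$ that equals $1$ near $0$, and let $f_r(x)=\sum_a g(a)\,b((x-a)/r)$. For small $r>0$, this function lies in $j(E)$ and has the required values. Moreover,
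\[
 \|f_r\|_A=\int|\beta(\xi)|\,\bigl|\hat g\bigl((e^{i\xi\cdot x/r})_{x\in X}\bigr)\bigr|\,d\xi .
\]
By independence and the Riemann--Lebesgue lemma, the image of $|\beta(\xi)|\,d\xi$ in $\T^X$ converges weak$^*$ to $\|b\|_A$ times Haar measure as $r\to0$. Hence $C=2\|b\|_A$ will do.
\end{proof}

The next statement combines the Balog--Szemer\'edi--Gowers theorem with Freiman's theorem (see \cite[Chapters 2 and 5]{TV1}).

\begin{theorem}\label{freiman}
For every $c>0$, there is $K\ge1$ with the following property. If $B\subset\Z^d$ is finite and non-empty, and $b_1-b_2=b_3-b_4$ has at least $c|B|^3$ solutions in $B$, then there is a progression
\[
 Q=\{a+n_1v_1+\dots+n_rv_r:0\le n_i<N_i\}\subset\Z^d
\]
with $r\le K$, $N_1\cdots N_r\le K|B|$, and $|B\cap Q|\ge|B|/K$.
\end{theorem}

\section{Affine combinations that avoid a closed set}

An affine subspace contains all affine combinations of its points. The following definition describes the opposite behavior.

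\begin{definition}\label{escape}
Let $E\subset\R^d$ be closed, and let $P\subset E$ be non-empty, compact, and perfect. We say that $P$ \emph{escapes} $E$ if the following holds for all $m,M,L\in\mathbb N$ and all pairwise disjoint, non-empty, relatively open $U_1,\dots,U_m\subset P$. There are an index $l$, points $y_1,\dots,y_M\in U_l$, and points $x_k\in U_k$ for $k\ne l$, such that $E$ contains none of the \emph{test points}
\begin{align*}
 &\textstyle\sum_i\alpha_iy_i &&\textstyle(\alpha\in\Z^M,\ \sum_i\alpha_i=1,\ 1<|\alpha|\le L),\\
 &\textstyle x_k+\sum_i\alpha_iy_i &&\textstyle(k\ne l,\ \alpha\in\Z^M,\ \sum_i\alpha_i=0,\ 0<|\alpha|\le L).
\end{align*}
\end{definition}

Each $\alpha$ that occurs here has at least two non-zero entries. By shrinking the sets $U_k$, we can force all test points into a given neighborhood of $P$. The conclusion is stable under small perturbations of the points $y_i$ and $x_k$.

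For a non-empty compact set $V\subset\R^d$, choose $A_n(V)\subset V$ containing exactly one point from each half-open dyadic cube of side $2^{-n}$ that meets $V$. Let $\mu_{V,n}$ be the uniform probability measure on $A_n(V)$. We call $V$ \emph{null on lines} if it meets every line in a set of length zero.

\begin{lemma}\label{energy}
Let $V$ be compact and null on lines, and suppose that $\mu_{V,n}$ converges weak$^*$, along a sequence of indices $n$, to a measure without atoms. Let $\alpha,\beta$ be non-zero integers. Then, along this sequence,
\[
 \sup_{t\in\R^d}(\mu_{V,n}\otimes\mu_{V,n})\{(y,y'):\alpha y+\beta y'+t\in V\}\to0 .
\]
\end{lemma}

\begin{proof}
Assume otherwise; we pass to subsequences freely. Let
\[
 B_n=\{\lfloor2^ny\rfloor:y\in V\}\subset\Z^d,
\]
so that $|B_n|=|A_n(V)|$. Rounding produces errors bounded in terms of $\alpha$ and $\beta$. Hence there are $c>0$ and $t_n\in\Z^d$ such that $\alpha b+\beta b'+t_n\in B_n$ for at least $c|B_n|^2$ pairs $(b,b')\in B_n^2$. By the Cauchy--Schwarz inequality, $\alpha(b_1-b_2)=\beta(b_3-b_4)$ has at least $c^2|B_n|^3$ solutions in $B_n$. By a second application of that inequality, so does $b_1-b_2=b_3-b_4$.

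Let $Q_n$ be given by Theorem \ref{freiman}. We may suppose that $r$ is constant, and that each $N_i$ is constant or tends to infinity. Consider an index $i$ with $N_i\to\infty$. By averaging, some arithmetic progression of length $N_i$ and step $v_i$ has at least $N_i/K^2$ of its terms in $B_n$. Since the sets $2^{-n}B_n$ are uniformly bounded, $2^{-n}N_iv_i$ is bounded, and we may suppose that it converges.

If the limit were non-zero, the uniform measures on these progressions, rescaled by $2^{-n}$, would accumulate at normalized length on a segment. That measure would give mass at least $K^{-2}$ to every closed neighborhood of $V$, and hence to $V$. This is impossible, so $2^{-n}N_iv_i\to0$.

It follows that $2^{-n}Q_n$ is covered by a bounded number of sets whose diameters tend to zero. As $|B_n\cap Q_n|\ge|B_n|/K$, the limit of the measures $\mu_{V,n}$ has an atom, a contradiction.
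\end{proof}

\begin{lemma}\label{cantor}
Let $P\subset\R^d$ be non-empty, compact, perfect, totally disconnected, and null on lines. Then $P$ escapes itself.
\end{lemma}

\begin{proof}
There are only countably many clopen subsets of $P$. We may therefore restrict $n$ to a sequence along which $\mu_{V,n}$ converges, say to $\mu_V$, for every non-empty clopen $V\subset P$. For each such $V$, choose $\rho(V)>0$ so that every point of $P$ at distance less than $\rho(V)$ from $V$ lies in $V$.

Let $M$, $L$, and $U_1,\dots,U_m$ be given; we may suppose that the $U_k$ are clopen. Call a clopen subset of $U_1\cup\dots\cup U_m$ \emph{admissible} if it meets every $U_k$.

\emph{Case 1: $\mu_V$ has no atoms for some admissible $V$.} Choose $l$ and a clopen set $U\subset V\cap U_l$ of diameter less than $\rho(V)/L$ with $\mu_V(U)>0$. Fix $x_k\in V\cap U_k$ for $k\neq l$, and pick $y_1,\dots,y_M$ independently and uniformly from $A_n(V)\cap U$. A test point can lie in $P$ only if it lies in $V$. Condition on all the $y_i$ except two with non-zero coefficients. Lemma \ref{energy} shows that the probability of this event tends to zero. For large $n$, some choice thus works for all test points.

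\emph{Case 2: $\mu_V$ has an atom for every admissible $V$.} Let
\[
 \eta=3^{-d}m^{-1}(2L+1)^{-M}.
\]
We construct admissible sets $V_1\supset\dots\supset V_{mM+1}$, starting from an arbitrary one. Given $V_i$, write $\mu_i=\mu_{V_i}$ and $\rho_i=\rho(V_i)$, and choose an atom $a_i$ of $\mu_i$. Let $F_i$ be the finite set of points of $\mu_i$-mass at least $\eta\mu_i(\{a_i\})$. Choose $V_{i+1}$ so that:
\begin{itemize}
\item[(a)] if $a_i\in U_k$, then $V_{i+1}\cap U_k$ lies in the ball $B(a_i,\rho_i/2L)$;
\item[(b)] $\beta x+\sum_{h\le i}\alpha_ha_h\notin F_1\cup\dots\cup F_i$ whenever $x\in V_{i+1}$ and $\beta,\alpha_1,\dots,\alpha_i$ are integers of modulus at most $L$ with $\beta\ne0$.
\end{itemize}
This is possible because (b) excludes only finitely many $x$ and $P$ is perfect.

Some $U_l$ contains $a_i$ for $M$ of the indices $i\le mM$, and we use these indices to label the $y_i$. Fix $x_k\in V_{mM+1}\cap U_k$ for $k\ne l$. For a small $r>0$, pick the $y_i$ independently, with $y_i$ uniform in $A_n(V_i)\cap B(a_i,r)\subset U_l$.

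Consider a test point $z$, and let $i$ be the first index with $\alpha_i\neq0$. Let $b$ be the point obtained from $z$ by replacing each $y_h$ with $a_h$, so that $|z-b|\le Lr$. By (b), applied to $x_k$ or to the last $a_h$ that occurs, we have $b\notin F_i$. Hence, for small $r$,
\[
 \mu_i(\overline B(b,Lr))<\eta\mu_i(\{a_i\}).
\]
By (a), the distance from $b$ to $V_i$ is at most $\rho_i/2$. For small $r$, the condition $z\in P$ therefore forces $z\in V_i\cap\overline B(b,Lr)$.

When all other $y_h$ are fixed, at most $3^d$ values of $y_i$ put $z$ into a given dyadic cube of side $2^{-n}$. Consequently,
\[
 \limsup_n\,\operatorname{Prob}(z\in P)\le3^d\,\frac{\mu_i(\overline B(b,Lr))}{\mu_i(\{a_i\})}<3^d\eta .
\]
There are at most $m(2L+1)^M$ test points, so for large $n$ some choice works for all of them.
\end{proof}

We can now treat general sets. Sums of planar continua, which appear in the proof, are studied in \cite{BJJ}.

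\begin{proposition}\label{exists}
Let $E\subset\R^d$ be closed. Suppose that there are an affine subspace $H$ and an open set $O$ such that $E\cap H\cap O$ is uncountable and contains no segment. Then some $P\subset E$ escapes $E$.
\end{proposition}

\begin{proof}
Take $H$ of minimal dimension. Test points formed from points of $H$ lie in $H$, so we may suppose that $H=\R^d$. Then every affine hyperplane meets $E\cap O$ in a countable set.

We first observe that a non-empty, compact, perfect set $P\subset E\cap O$ escapes $E$ if
\begin{equation}\label{baire}
 \alpha U+\beta U'+t\not\subset E\cap O
\end{equation}
for all non-zero integers $\alpha,\beta$, all $t\in\R^d$, and all non-empty, relatively open $U,U'\subset P$. Indeed, shrink the $U_k$ so that all test points lie in $O$, take $l=1$, and fix any points $x_k$. By (\ref{baire}), each test point avoids $E$ on a dense open subset of $U_1^M$, and finitely many such sets have a common point.

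\emph{Case 1: $E\cap O$ contains a compact connected set $P$ with more than one point.} Then $d\ge2$. Every non-empty, relatively open subset of $P$ contains a non-degenerate continuum. If (\ref{baire}) fails, then $E\cap O$ thus contains a sum $K_1+K_2$ of two such continua, and neither lies in a line. Hence there is a linear map $\ell\colon\R^d\to\R^2$ with $e_i\in\ell(K_i)-\ell(K_i)$ for $i=1,2$, where $e_1,e_2$ is the standard basis.

The set $\ell(K_1)+\Z e_1$ is connected and runs the whole length of a horizontal strip. For any $p\in\R^2$, the set $p-\ell(K_2)+\Z e_2$ does the same in a vertical strip, so the two sets meet. This shows that $\ell(K_1+K_2)+\Z^2=\R^2$. Some line therefore meets $\ell(K_1+K_2)$ in an uncountable set, and its preimage is a hyperplane that meets $E\cap O$ in an uncountable set. This contradiction proves (\ref{baire}).

\emph{Case 2: $d=1$, and $E\cap O$ has positive measure.} Restrict Lebesgue measure to a compact subset of $E\cap O$ of positive measure, and let $P$ be the support. By Steinhaus' theorem, the left-hand side of (\ref{baire}) contains an interval, so (\ref{baire}) holds.

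\emph{Case 3: neither of the above applies.} Then all compact subsets of $E\cap O$ are totally disconnected and null on lines. The perfect kernel of $E\cap O$ thus has a non-empty, compact, relatively open subset $P$. After shrinking $O$, the set $(E\cap O)\setminus P$ is countable.

Lemma \ref{cantor} yields points whose test points lie in $O\setminus P$. Now perturb $y_1,\dots,y_M$ within $P$, one after the other, so that no test point lies in $(E\cap O)\setminus P$. Only countably many values are forbidden at each step, whereas non-empty open subsets of $P$ are uncountable.
\end{proof}

We shall need to split several points at once. Let $J$ be the disjoint union of non-empty finite sets $J_1,\dots,J_m$. The restrictions of $\alpha\in\Z^J$ to $J_1,\dots,J_m$ are its \emph{blocks}, and
\[
 \deg\alpha=\Bigl(\sum_{w\in J_1}\alpha_w,\dots,\sum_{w\in J_m}\alpha_w\Bigr)\in\Z^m .
\]
We call $\alpha\neq0$ \emph{special} if its first non-zero block is a standard basis vector. The standard basis of $\Z^m$ is denoted by $e_1,\dots,e_m$.

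\begin{corollary}\label{split}
Suppose that $P$ escapes $E$, let $X\subset P$ have $m$ elements, and let $L\in\mathbb N$ and $r>0$. Then there are an enumeration $x_1,\dots,x_m$ of $X$ and an independent family $(y_w)_{w\in J}$ in $P$ such that:
\begin{enumerate}
\item $|y_w-x_l|<r$ for $w\in J_l$;
\item if $|\alpha|\le L$, $\deg\alpha\in\{e_1,\dots,e_m\}$, and $\sum_w\alpha_wy_w\in E$, then $\alpha$ is special.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Definition \ref{escape}, with $M=|J_1|$, to small disjoint neighborhoods of the points of $X$. Call the point whose neighborhood is selected $x_1$; we obtain $y_w$ for $w\in J_1$. Let $\rho>0$ be smaller than the distance from $E$ to each test point. Intersect each remaining neighborhood with the ball of radius $\rho/L$ about the auxiliary point chosen in it. Repeat the procedure with these $m-1$ sets and $J_2$, and so on.

Let $|\alpha|\le L$ and $\deg\alpha=e_k$, and let the first non-zero block of $\alpha$ have index $l$, so that $l\le k$. Unless $\alpha$ is special, $\sum_w\alpha_wy_w$ differs from a test point of stage $l$ by less than the number $\rho$ of that stage. This test point is of the first kind if $l=k$, and of the second kind if $l<k$. This proves (ii).

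Conditions (i) and (ii) are open and $P$ is perfect. Perturbing the $y_w$ one at a time therefore makes them independent.
\end{proof}

\section{Level sets in free abelian groups}

The set $E$ plays no part in this section. In the next proposition, it is essential that the constants in (i) and (v) do not depend on $m$.

\begin{proposition}\label{level}
Let $\omega$ be a probability measure on $\{e_1,\dots,e_m\}$, and let $\sigma$ and $\tau$ be finitely supported functions on $\Z^m$ that vanish at $0$. Let $\zeta\in(0,1)$ be rational, and let $\eta>0$. Then there are a finite set $J=J_1\sqcup\dots\sqcup J_m$, an integer $k>1/\eta$, a function $F\in B(\Z^J)$, a probability measure $\omega'$ on the standard basis of $\Z^J$, and finitely supported functions $\sigma',\tau_0,\tau_1$ on $\Z^J$ such that:
\begin{enumerate}
\item $\|F\|_B\le3k/\zeta$, and $F(\alpha)=0$ for every special $\alpha$;
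\item if $\sigma'(\alpha)\ne0$, then $F(\alpha)=1$ and $\alpha$ has exactly one non-zero block, whose entries sum to $1$;
\item if $\tau_0(\alpha)\neq0$, then $F(\alpha)=0$ and $\deg\alpha\in\supp\tau\cup\{e_1,\dots,e_m\}$; if $\tau_1(\alpha)\ne0$, then $F(\alpha)=k$ and $\deg\alpha\in\supp\sigma$;
\item $\|\sigma'-\omega'\|_{PM}\le\eta$;
\item $\|\tau_0+\tau_1-k\sigma'\|_{PM}\le\|\sigma+\tau\|_{PM}+2\zeta\|\sigma-\omega\|_{PM}+2\zeta^2\|\sigma\|_{PM}+\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta=\eta/4$, and fix an integer $D\ge2m/\delta^2$. Choose $n\ge2D^2$ such that $k=\zeta n$ is an integer larger than $1/\eta$ and $2D^3/n\le\eta/4$. Put $N=n+D^2$, and let $S$ be the disjoint union of two sets $S^+$ and $S^-$ with $N$ elements each. Finally, let $q$ be an integer so large that $(1-1/q)^{-2N}\le2$. We shall enlarge $q$ in Step 5.

\emph{Step 1: the function $F$.} Let $W=(\Z/q\Z)^m$. For $1\le l\le m+1$, let $W_l$ be the subgroup on which the first $l-1$ coordinates vanish. The sets
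\[
 J_l=(W_l\setminus W_{l+1})^S\qquad(l=1,\dots,m)
\]
are disjoint subsets of $W^S$. Define $\pi\colon\Z^J\to W^S$ by $\pi(\alpha)=\sum_{w\in J}\alpha_ww$. For $s\in S$, let $g_s$ be the indicator function of the subgroup $\{\alpha:\pi(\alpha)_s=0\}$, and put
\[
 F=\sum_{s\in S^+}g_s-\sum_{s\in S^-}g_s .
\]
Then $\|F\|_B\le2N\le3n=3k/\zeta$. If $\alpha$ is special and its first non-zero block has index $l$, then $\pi(\alpha)_s\in W_l\setminus W_{l+1}$ for every $s$. Hence (i) holds.

\emph{Step 2: the functions $\Phi_B\nu$.} We first construct the Fourier transforms of $\sigma',\tau_0,\tau_1$ approximately, as continuous functions on $\T^J$. Two compact groups act on $\T^J$. An element $\lambda\in\T^m$ multiplies $\gamma_w$ by $\lambda_l$ for $w\in J_l$, and a character $\theta$ of $W^S$ multiplies $\gamma_w$ by $\theta(w)$. Let $\Gamma_s$ be the group of characters of $W^S$ that depend only on the coordinate $s$. Averaging a function over $\Gamma_s$ multiplies its Fourier coefficients by $g_s$.

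For $\gamma\in\T^J$ and a character $\chi=(\chi_s)_{s\in S}$ of $W_l^S$, put
\[
 c_l(\gamma,\chi)=\frac1{|J_l|}\sum_{w\in J_l}\gamma_w\chi(w),\qquad \supp\chi=\{s:\chi_s\ne1\}.
\]
Then $|c_l(\gamma,\chi)|\le1$, and Parseval's identity gives
\[
 \sum_\chi|c_l(\gamma,\chi)|^2=|W_l^S|/|J_l|\le2 .
\]
Call $(l,\chi)$ a \emph{peak} of $\gamma$ if $|c_l(\gamma,\chi)|\ge\delta$. Every $\gamma$ has at most $D$ peaks.

Let $h(z)=z\max(0,1-\delta/|z|)$, with $h(0)=0$. For $B\subset S$, define $Z^B=(Z_1^B,\dots,Z^B_m)$ by
\[
 Z_l^B(\gamma)=\sum_{\supp\chi\subset B}h(c_l(\gamma,\chi)).
\]
These functions are continuous. Only peaks contribute, so $|Z^B_l|\le D$. Moreover, $Z^B_l(\lambda\gamma)=\lambda_lZ_l^B(\gamma)$, and $Z^B$ is invariant under $\Gamma_s$ for $s\in B$.

For a finitely supported $\nu$ on $\Z^m$, put
\[
 \Phi_B\nu=\sum_{a\in\Z^m}\nu(a)\,(Z^B)^a\in C(\T^J),
\]
where a negative power $z^{-i}$ is to be read as $\bar z^{\,i}$. With this convention, $z\mapsto\sum_a\nu(a)z^a$ is the Poisson integral of $\hat\nu$ on the polydisc. Hence
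\begin{equation}\label{poisson}
 |\Phi_B\nu(\gamma)|\le\|\nu\|_{PM}\qquad\text{whenever }\max_l|Z^B_l(\gamma)|\le1 .
\end{equation}
The Fourier coefficient of $\Phi_B\nu$ at $\alpha$ vanishes unless
\begin{equation}\label{spec}
 \deg\alpha\in\supp\nu\qquad\text{and}\qquad g_s(\alpha)=1\quad(s\in B).
\end{equation}

\emph{Step 3: dependence on $B$.} Let $(l,\chi)$ and $(l',\chi')$ be peaks of $\gamma$ with $l\le l'$. We say that they \emph{agree at} $s$ if $\chi_s$ restricts to $\chi'_s$ on $W_{l'}$. A set $R\subset S^+$ with $n$ elements is \emph{good} for $\gamma$ if any two peaks that agree on $S\setminus R$ agree on all of $S$.

A good set exists: choose one coordinate of disagreement for each pair of peaks that has one, and let $R$ avoid these at most $D^2$ coordinates. For fixed $R$, the set $\Omega_R$ of all $\gamma$ for which $R$ is good is open, because a small change of $\gamma$ creates no new peaks. It is also invariant under both group actions.

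Take a continuous partition of unity subordinate to the cover $(\Omega_R)$, and average it over both actions. We obtain an invariant partition of unity $(\psi_R)$ such that $\psi_R$ vanishes off $\Omega_R$. By invariance, (\ref{spec}) also applies to the functions $\psi_R\Phi_B\nu$. Define
\[
 \Delta\nu=\sum_R\psi_R\sum_{s\in R}(\Phi_{\{s\}}\nu-\Phi_\emptyset\nu),\qquad
 \Theta\nu=\sum_R\psi_R\binom nk^{-1}\sum_{B\subset R,\ |B|=k}\Phi_B\nu .
\]
We claim that
\begin{equation}\label{taylor}
\begin{gathered}
 \|\Phi_\emptyset\nu\|_\infty\le\|\nu\|_{PM},\qquad\|\Delta\nu\|_\infty\le2\|\nu\|_{PM},\\
 \|\Theta\nu-\Phi_\emptyset\nu-\zeta\Delta\nu\|_\infty\le2\zeta^2\|\nu\|_{PM}.
\end{gathered}
\end{equation}

To see this, fix $\gamma$ and a set $R$ that is good for it. The peaks with support in $R$ agree off $R$, and hence everywhere. So there is at most one of them for each $l$, and their supports decrease as $l$ increases. In particular, (\ref{poisson}) applies to all $B\subset R$.

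Enumerate $R=\{s_1,\dots,s_n\}$ so that each of these supports is an initial segment. For $B\subset R$, we then have $Z^B(\gamma)=Z^\emptyset(\gamma)$ if $s_1\notin B$, and $Z^B(\gamma)=Z^{\{s_1\}}(\gamma)$ if $s_1\in B$ and $s_2\notin B$. At $\gamma$, it follows that
\[
 \sum_{s\in R}(\Phi_{\{s\}}\nu-\Phi_\emptyset\nu)=\Phi_{\{s_1\}}\nu-\Phi_\emptyset\nu .
\]
A uniformly random $k$-element set $B\subset R$ contains $s_1$ with probability $\zeta$. Hence
\[
 \mathbb E\,\Phi_B\nu-\Phi_\emptyset\nu-\zeta(\Phi_{\{s_1\}}\nu-\Phi_\emptyset\nu)
 =\mathbb E\bigl[1_{\{s_1,s_2\}\subset B}\,(\Phi_B\nu-\Phi_{\{s_1\}}\nu)\bigr].
\]
The event $\{s_1,s_2\}\subset B$ has probability at most $\zeta^2$. Multiplying by $\psi_R(\gamma)$ and summing over $R$ yields (\ref{taylor}).

\emph{Step 4: the estimates.} Write $p_l=\omega(e_l)$, so that $\Phi_B\omega=\sum_lp_lZ_l^B$. Let $\omega'$ give mass $p_l/|J_l|$ to each basis vector in block $l$, so that $\widehat{\omega'}=\sum_lp_lc_l(\cdot,1)$. Put
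\begin{align*}
 Y&=\frac1n\sum_{s\in S^+}\Phi_{\{s\}}\omega,\qquad\qquad Y_1=\Theta\sigma,\\
 Y_0&=\Phi_\emptyset\tau+k\Phi_\emptyset\omega+\frac\zeta N\sum_R\psi_R\sum_{s\in S^+\setminus R}\ \sum_{t\in S^-}\Phi_{\{s,t\}}\omega .
\end{align*}
Since there are at most $D$ peaks,
\[
 \sum_{s\in S^+}|\Phi_{\{s\}}\omega-\Phi_\emptyset\omega|\le D,\qquad
 \sum_{t\in S^-}|\Phi_{\{s,t\}}\omega-\Phi_{\{s\}}\omega|\le D\quad(s\in S^+).
\]
The first inequality, together with $|h(z)-z|\le\delta$, gives
\begin{equation}\label{four}
 \|Y-\widehat{\omega'}\|_\infty\le\delta+(D^2+D)/n\le\eta/2 .
\end{equation}
Next, we have
\[
 kY=k\Phi_\emptyset\omega+\zeta\Delta\omega+\zeta\sum_R\psi_R\sum_{s\in S^+\setminus R}\Phi_{\{s\}}\omega .
\]
As $|S^+\setminus R|=D^2$, the second inequality shows that $Y_0-kY$ differs from $\Phi_\emptyset\tau-\zeta\Delta\omega$ by at most $D^3/N$. By (\ref{taylor}), the function $Y_0+Y_1-kY$ then differs from
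\[
 \Phi_\emptyset(\sigma+\tau)+\zeta\Delta(\sigma-\omega)
\]
by at most $2\zeta^2\|\sigma\|_{PM}+D^3/N$. Using (\ref{taylor}) again, we obtain
\begin{equation}\label{five}
 \|Y_0+Y_1-kY\|_\infty\le\|\sigma+\tau\|_{PM}+2\zeta\|\sigma-\omega\|_{PM}+2\zeta^2\|\sigma\|_{PM}+\frac\eta2 .
\end{equation}

\emph{Step 5: exact supports.} The functions $Y,Y_0,Y_1$ are linear combinations of terms $\Psi=\psi\,\Phi_B\nu$, where $\nu\in\{\sigma,\tau,\omega\}$ and $\psi$ is $1$ or some $\psi_R$. The number of terms and their coefficients do not depend on $q$. All terms are bounded by a constant $K$ that does not depend on $q$ either.

Let $s\notin B$, $\theta\in\Gamma_s$, and $\gamma\in\T^J$. Since $\nu(0)=0$, the value $\Psi(\theta\gamma)$ can be non-zero only if $Z^B(\theta\gamma)\ne0$. This requires a peak $(l,\chi)$ of $\gamma$ with $\chi_s=\theta_s|_{W_l}$. As $|W_l|\ge q$, the proportion of such $\theta$ in $\Gamma_s$ is at most $D/q$. The average of $\Psi$ over $\Gamma_s$ is thus bounded by $KD/q$.

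Consequently, multiplying the Fourier coefficients of $\Psi$ by $\prod_{s\notin B}(1-g_s)$ changes $\Psi$ by at most $2^{2N}KD/q$. By (\ref{spec}), the remaining coefficients sit at points $\alpha$ with
\[
 \deg\alpha\in\supp\nu\qquad\text{and}\qquad F(\alpha)=|B\cap S^+|-|B\cap S^-| .
\]
Modify every term in this way, and then replace it with a Fej\'er mean. This turns $Y,Y_0,Y_1$ into trigonometric polynomials $\widehat{\sigma'},\widehat{\tau_0},\widehat{\tau_1}$, and (iii) holds. So does (ii), because $Z_l^{\{s\}}$ depends only on the coordinates in $J_l$. If $q$ and then the order of the Fej\'er means are large enough, (iv) and (v) follow from (\ref{four}) and (\ref{five}).
\end{proof}

\section{(Non-)existence of approximate identities}

Let $E\subset\R^d$ be closed, and suppose that $P$ escapes $E$. A \emph{configuration} $(X,\omega,T,\kappa,u,\varphi)$ consists of:
\begin{itemize}
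\item a finite, independent set $X\subset P$ and a probability measure $\omega$ on $X$;
\item a finitely supported function $T$ on $\Z^X$ with $T(0)=0$;
\item a real number $\kappa\ne0$ and a function $u\in j(E)$ that, near each point of $\supp T$, is constant with value $0$ or $\kappa$;
\item a finitely supported function $\varphi$ on $\Z^X$ with $\varphi=1$ on $X\cup\supp(uT)$ and $E\cap\supp\varphi=X$.
\end{itemize}
The next lemma passes from one configuration to another in which both $\kappa$ and $uT-\omega$ are as small as we please.

\begin{lemma}\label{step}
Let $(X,\omega,T,\kappa,u,\varphi)$ be a configuration, let $\zeta\in(0,1)$ be rational, and let $\epsilon>0$. Then there is a configuration $(X',\omega',T',\kappa',u',\varphi')$ such that:
\begin{enumerate}
\item $\|\varphi'\|_A\le2|X|$, $|\kappa'|\le\epsilon$, and $\|u'T'-\omega'\|_{PM}\le\epsilon$;
\item $\|u'-u\|_A\le6C|\kappa|\,\|\varphi\|_A/\zeta$, with $C$ as in Lemma \ref{bump};
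\item $\displaystyle\|T'\|_{PM}\le\|T\|_{PM}+\frac{2\zeta}{|\kappa|}\|uT-\omega\|_{PM}+\frac{2\zeta^2}{|\kappa|}\|uT\|_{PM}+\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=|X|$, $\sigma=uT$, and $\tau=\kappa T-\sigma$. Then $u=\kappa$ near $\supp\sigma$, and $u=0$ near $X\cup\supp\tau$.

Each enumeration of $X$ identifies $\Z^X$ with $\Z^m$. For each enumeration, apply Proposition \ref{level} with $\eta=\epsilon\min(|\kappa|,|\kappa|^{-1})$. Choose also a finitely supported $\varphi_0$ on $\Z^J$, with $\|\varphi_0\|_A\le2$, that equals $1$ on the standard basis and on the supports of $\sigma',\tau_0,\tau_1$. There are only finitely many enumerations, so there is one $L$ with $|\alpha|\le L$ on the supports of all these functions $\varphi_0$.

Choose $r>0$ such that $u$ is constant on the ball of radius $2Lr$ about each point of $X\cup\supp T$, and such that the balls of this radius about the points of $\supp\varphi\setminus X$ miss $E$. Apply Corollary \ref{split} with blocks at least as large as any of the sets $J_l$ just obtained. We use the enumeration it provides, together with the corresponding data, and discard superfluous points.

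Let $X'=\{y_w:w\in J\}$, and identify $\Z^J$ with $\Z^{X'}$. For $\alpha\in\supp\varphi_0$, the points of $\R^d$ represented by $\alpha$ and by $\deg\alpha$ are at most $Lr$ apart. Put
\[
 g=F\cdot(\varphi\circ\deg)\cdot\varphi_0,\qquad\text{so that}\qquad\|g\|_A\le6k\|\varphi\|_A/\zeta .
\]
We claim that $\supp g$ misses $E$. If $\alpha\in E\cap\supp g$, then $\deg\alpha\in X$ by the choice of $r$. By Corollary \ref{split}, $\alpha$ is special, and so $F(\alpha)=0$, a contradiction.

Let $f\in j(E)$ be given by Lemma \ref{bump} for $g$ and $K=\supp\varphi_0$. Define
\[
 u'=u-\frac\kappa kf,\qquad\kappa'=-\frac\kappa k,\qquad T'=\frac1\kappa(\tau_0+\tau_1-k\sigma').
\]
By parts (ii) and (iii) of Proposition \ref{level}, the pair $(u,f)$ equals $(0,0)$ near $\supp\tau_0$, $(\kappa,k)$ near $\supp\tau_1$, and $(0,1)$ near $\supp\sigma'$. Hence $u'$ vanishes near the first two sets and equals $\kappa'$ near the third. In particular, $u'T'=\sigma'$. Also, $T'(0)=0$, because $\deg$ does not vanish on these supports.

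Finally, let $\Lambda_l$ be the coset in $\Z^J$ of all $\alpha$ that are supported in $J_l$ and have $\deg\alpha=e_l$. Put $\varphi'=\varphi_0\sum_l1_{\Lambda_l}$. Then $\|\varphi'\|_A\le2m$, and $\varphi'=1$ on $X'\cup\supp\sigma'$. The only special vectors in $\Lambda_l$ are basis vectors, so $E\cap\supp\varphi'=X'$.

We have thus obtained a configuration. Estimate (ii) follows from the bound on $\|g\|_A$. The remaining estimates follow from $k>1/\eta$ and parts (iv) and (v) of Proposition \ref{level}.
\end{proof}

We come to the main construction.

\begin{theorem}\label{main}
Let $E\subset\R^d$ be closed. Suppose that there are an affine subspace $H$ and an open set $O$ such that $E\cap H\cap O$ is uncountable and contains no segment. Then there are $u\in J(E)$ and $T\in PM(\R^d)$ such that $uT$ is a probability measure on $E$. In particular, $u\notin\overline{u\,I(E)}$.
\end{theorem}

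\begin{proof}
Choose $P$ by Proposition \ref{exists}, and take $x\in P\setminus\{0\}$. Then $X=\{x\}$, $\omega=\varphi=\delta_x$, $T=0$, $\kappa=1$, and $u=0$ form a configuration. We construct configurations, indexed by $i\ge1$, with
\begin{equation}\label{small}
 \|\varphi_i\|_A\,\|u_iT_i-\omega_i\|_{PM}\le8^{-i}\qquad\text{and}\qquad\|\varphi_i\|_A^2\,|\kappa_i|\le8^{-i}.
\end{equation}
The bound for $\|\varphi'\|_A$ in Lemma \ref{step}(i) does not depend on $\epsilon$. Hence (\ref{small}) can be achieved at each step by taking $\epsilon$ small. For $i=1$, apply the lemma to the configuration above with $\zeta=1/2$.

Given the $i$-th configuration, choose a rational $\zeta$ with
\[
 2^i|\kappa_i|\,\|\varphi_i\|_A\le\zeta\le2^{i+1}|\kappa_i|\,\|\varphi_i\|_A .
\]
Since $\|\varphi_i\|_A\ge1$, we have $\zeta\le1/2$ and $\|u_iT_i\|_{PM}\le2$. Apply Lemma \ref{step} with $\epsilon\le2^{-i}$ so small that (\ref{small}) holds for $i+1$. Then
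\[
 \|u_{i+1}-u_i\|_A\le6C\,2^{-i},\qquad
 \|T_{i+1}\|_{PM}\le\|T_i\|_{PM}+4\cdot4^{-i}+16\cdot2^{-i}+2^{-i}.
\]
So $(u_i)$ converges in norm to some $u\in J(E)$, and $(T_i)$ is bounded.

Along a subsequence, $T_i$ converges weak$^*$ to some $T$, and $\omega_i$ converges weak$^*$ to a probability measure $\omega$ on the compact set $P$. Along this subsequence, $u_iT_i\to uT$ weak$^*$. By (\ref{small}), $uT=\omega$.

Testing against a bounded approximate identity of $A(\R^d)$ gives $\langle u,T\rangle=1$. On the other hand, $\langle uv,T\rangle=\int v\,d\omega=0$ for all $v\in I(E)$.
\end{proof}

The classification now follows.

\begin{theorem}\label{class}
Let $G$ be $\R^d$ or $\T^d$, and let $E\subset G$ be a closed set that contains no segment. Then the following are equivalent:
\begin{enumerate}
\item $E$ is countable.
\item $E$ is a Ditkin set.
\item $I(E)$ has an approximate identity.
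\item Some closed ideal of $A(G)$ with hull $E$ has approximate units.
\end{enumerate}
\end{theorem}

\begin{proof}
That (i) implies (ii) and (iii) is the classical Wiener--Ditkin argument, which we recall. Let $u_1,\dots,u_n\in I(E)$ and $T_1,\dots,T_n\in PM(G)$ be such that $S=\sum_iu_iT_i$ annihilates $j(E)$. Suppose that $S\ne0$. Its support is countable, and thus has an isolated point $x$. Since points are sets of synthesis, $S=c\delta_x$ near $x$, with $c\ne0$.

As $u_i(x)=0$, the functions $b_r=b((\cdot-x)/r)$, with $b$ as in Lemma \ref{bump}, satisfy $\|b_ru_i\|_A\to0$ as $r\to0$. Hence $c=\lim_r\langle b_r,S\rangle=0$, a contradiction. So $S=0$, and thus $\sum_i\langle u_i,T_i\rangle=0$. By the Hahn--Banach theorem, $j(E)$ contains an approximate identity for $I(E)$.

Each of (ii) and (iii) clearly implies (iv).

(iv) $\Longrightarrow$ (i): Suppose that $E$ is uncountable. It suffices to find $u\in J(E)$ with $u\notin\overline{u\,I(E)}$. For $G=\R^d$, this is Theorem \ref{main}.

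For $G=\T^d$, apply that theorem to the preimage of $E$ in $\R^d$, and write $uT=\omega$. Choose smooth functions $f_1,f_2\ge0$, supported in a small ball, with $\int f_1\,d\omega=1$ and $f_1f_2=f_1$. Since $A(\R^d)$ and $A(\T^d)$ coincide locally, we may regard $f_1u$ as an element of $J(E)$ and $f_2T$ as an element of $PM(\T^d)$. Their product $f_1\omega$ is a probability measure on $E$, and we conclude as before.
\end{proof}

\begin{examples}
A closed, nowhere dense subset of $\R$ or $\T$ is a Ditkin set precisely when it is countable. In particular, the Cantor set (\cite{Her1}) and all non-empty perfect Kronecker sets in $\T$ (\cite{Var}) are sets of synthesis, but not Ditkin sets. The same is true of the circle in $\R^2$ (\cite{Her2}).
\end{examples}

Since Theorem \ref{main} needs only one suitable slice of $E$, it also applies to many sets that contain segments.

\begin{corollary}
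A connected $C^2$-submanifold $E$ of $\R^d$ that is closed as a subset and has no boundary is a Ditkin set if and only if it is an affine subspace.
\end{corollary}

\begin{proof}
Affine subspaces are closed cosets, and hence Ditkin sets. If $E$ is not affine, then its second fundamental form is non-zero on $(v,v)$ for some tangent vector $v$ at some point $x$. Let $H$ be the affine subspace through $x$ spanned by $v$ and the normal space. Then $H$ is transversal to $E$ at $x$, and near $x$ the set $E\cap H$ is a curve with non-zero curvature. Hence Theorem \ref{main} applies.
\end{proof}

We end by returning to amenability. A Banach algebra is \emph{pseudo-amenable} if it has an approximate diagonal that need not be bounded (\cite{GZ}).

\begin{corollary}
Let $G$ be $\R^d$ or $\T^d$, and let $I$ be a closed ideal of $A(G)$ whose hull contains no segment. Then $I$ is pseudo-amenable if and only if its hull is countable.
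\end{corollary}

\begin{proof}
Multiplication maps an approximate diagonal to an approximate identity, so the condition is necessary by Theorem \ref{class}.

Conversely, if the hull $E$ is countable, then $I=I(E)$ has an approximate identity. Given a finite set $\mathcal F\subset I$ and $\epsilon>0$, choose $v,v'\in I$ with $\|uvv'-u\|_A<\epsilon$ for $u\in\mathcal F$. Let $(d_\alpha)$ be an approximate diagonal for the amenable algebra $A(G)$. For large $\alpha$, the element $(v\otimes v')d_\alpha$ of $I\hat\otimes I$ satisfies the two conditions for an approximate diagonal on $\mathcal F$ up to $\epsilon$.
\end{proof}

\begin{remark}
For a closed, nowhere dense set $E\subset\T$, three versions of amenability can now be compared. The ideal $J(E)$ is always weakly amenable, because its square is dense in it (\cite{Gro}). It is pseudo-amenable exactly when $E$ is countable. It is amenable exactly when $E$ is finite, by the coset ring theorem of \cite{FKLS}.
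\end{remark}

\end{document}
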